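\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Ss}{{\mathbb S}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Boundary layers with measurable coefficients]{Optimal rates for boundary layers in periodic homogenization with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet problem with oscillating data for symmetric divergence type elliptic systems whose periodic coefficients are only bounded and measurable. First, we prove that in uniformly convex domains homogenization holds in $L^2$ with rate $\e^{1/2}$ if $d\ge3$ and $\e^{1/3}$ if $d=2$, up to an arbitrarily small loss in the exponent. The former rate is optimal, and was known only for smooth coefficients. Second, we show by a lattice point construction that the exponent $1/3$ is optimal as well. We also obtain an estimate in arbitrary $C^{1,1}$ domains, almost Lipschitz continuity of boundary layer tails, and first order expansions of solutions and eigenvalues for periodic composites.
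\end{abstract}

\maketitle

\section{Introduction}

This paper is about the speed at which boundary layers homogenize when the coefficients of the operator have no regularity. Boundary layers determine the first correction to homogenized solutions and eigenvalues in a bounded domain. Starting with the work of G\'erard-Varet and Masmoudi \cite{GM1}, \cite{GM2}, a quantitative theory has been developed for them in curved domains, see \cite{AKMP}, \cite{SZ1}, \cite{SZ2}, \cite{Z1}. This theory requires smooth coefficients, so it leaves out a mixture of two materials, the basic example of the subject. Our aim is to remove this requirement and to find the best exponent of convergence in its absence.

For a bounded domain $D\subset\R^d$, $d\ge2$, and $0<\e\le1$, let $u_\e:D\to\R^m$ solve
\begin{equation}\label{problem}
-\nabla\cdot A(x/\e)\nabla u_\e=0\ \text{ in } D\qquad\text{and}\qquad u_\e=\phi(x)g(x/\e)\ \text{ on }\partial D.
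\end{equation}
The following assumptions are made in the whole paper.
\begin{itemize}
\item \textbf{(Periodicity)} $A$ and $g$ are $\Z^d$-periodic.
\item \textbf{(Ellipticity and symmetry)} Each $A(y)$ is a symmetric linear map of $\R^{m\times d}$, and $\lambda|Q|^2\le A(y)Q\cdot Q\le\lambda^{-1}|Q|^2$ for all $Q\in\R^{m\times d}$, with a fixed $\lambda>0$.
\item \textbf{(Regularity)} $A$ is measurable, $g\in H^1(\T^d;\R^m)$, and $\phi\in W^{1,\infty}(\R^d;\R)$.
\end{itemize}
The boundary condition means that $u_\e-\phi\,g(\cdot/\e)\in H^1_0(D)$. The expected limit of $u_\e$ is the solution of
\begin{equation}\label{limit}
-\nabla\cdot A^0\nabla u_0=0\ \text{ in } D\qquad\text{and}\qquad u_0=\phi(x)\mu_{n(x)}[g]\ \text{ on }\partial D.
\end{equation}
Here $A^0$ is the homogenized tensor and $n(x)$ is the inward unit normal. The vector $\mu_n[g]$ is the \emph{boundary layer tail}, the limit far from the boundary of the solution with data $g$ in a halfspace with normal $n$. We define it for every $n$ in \eqref{mu-def}. Let us review what is known.

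\medskip
\textbf{Smooth coefficients.} Let $A$, $g$ and $D$ be smooth and $D$ uniformly convex; symmetry is not needed here. The first rate for $\|u_\e-u_0\|_{L^2}$, with any exponent below $\frac{d-1}{3d+5}$, is due to \cite{GM2}. Armstrong, Kuusi, Mourrat and Prange \cite{AKMP} obtained any exponent below $1/2$ for $d\ge4$. Shen and Zhuge \cite{SZ1} obtained the same for $d=3$, and any exponent below $1/4$ for $d=2$. The tail is H\"older continuous in $n$ by \cite{FZ}, and belongs to $W^{1,q}(\Ss^{d-1})$ for all $q<\infty$ by \cite{SZ2}. Domains of finite type are treated in \cite{Z1}. Convergence without a rate holds whenever almost all normals are irrational, provided $A\in C^{1+[d/2]}$, see \cite{KLS}.

\medskip
\textbf{Lower bounds.} The rate $\e^{1/2}$ in $L^2$ cannot be improved even for constant coefficients \cite[Theorem 1.6]{ASS}. Convergence to the tail in a halfspace may be slower than any power \cite{P1}. Aleksanyan \cite{A} proved that it may be arbitrarily slow, and that the same is true for the oscillating Dirichlet problem, with a smooth non-oscillating operator, in a smooth convex domain with a flat side. These slow examples come from normals which are very well approximated by rational directions.

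\medskip
\textbf{Measurable coefficients.} On a flat side with rational normal the problem is periodic along the boundary and energy methods apply, see \cite{MV}, \cite{AA}. The eigenvalue formula of \cite{MV} is extended to bounded coefficients in \cite{OV}. For curved boundaries we know of no convergence rate in \eqref{problem}. The existing proofs use pointwise expansions of the Poisson kernel, and they average smooth periodic functions along hyperplanes by means of the decay of their Fourier coefficients. The introduction of \cite{AKMP} regards the smoothness of the data as what controls the rate, and not as a technical hypothesis.

\medskip
We use the following notation.
\begin{tabbing}
\hspace{2cm}\=\kill
$\T^d$, $\Ss^{d-1}$ \> the torus $\R^d/\Z^d$ and the unit sphere,\\
$P_n$ \> orthogonal projection onto $n^\perp$,\\
$\Omega_{n,s}$ \> the halfspace $\{y:\ y\cdot n>s\}$,\\
$\|\cdot\|_E$ \> the norm of $L^2(E)$; without a subscript, $E$ is the whole domain,\\
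$\zeta$ \> a smooth nonincreasing function, $\zeta=1$ on $(-\infty,\frac12]$, $\zeta=0$ on $[1,\infty)$,\\
$\kappa$ \> a nonnegative function in $C_c^\infty(0,1)$ with integral one,\\
$\chi_Q$ \> the mean zero solution in $H^1(\T^d)$ of $\nabla\cdot A(Q+\nabla\chi_Q)=0$.
\end{tabbing}
Thus $A^0Q=\int_{\T^d}A(Q+\nabla\chi_Q)$. We write $x\lesssim y$ for $x\le Cy$. Unless stated otherwise, constants depend only on $d,m,\lambda,D$ and the small exponent $\eta$. A convex $C^{1,1}$ domain is \emph{uniformly convex} if its Gauss map is bi-Lipschitz.

\subsection{Main results}

Set
\[
\gamma=\tfrac13,\quad p=\tfrac32\quad\text{if } d=2,\qquad\qquad \gamma=\tfrac12,\quad p=d-1\quad\text{if } d\ge3 .
\]

\begin{theorem}\label{thm-convex}
Let $D$ be a bounded uniformly convex $C^{1,1}$ domain. Then for every $\eta>0$
\[
\|u_\e-u_0\|_{L^2(D)}\le C\e^{\gamma-\eta}\|\phi\|_{W^{1,\infty}}\|g\|_{H^1(\T^d)}.
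\]
\end{theorem}

So for $d\ge3$ measurable coefficients give the same optimal exponent as constant ones. For $d=2$ the theorem improves the exponent $1/4$ of \cite{SZ1} even when $A$ is smooth and symmetric. Our second result shows that the new exponent is the right one.

\begin{theorem}\label{thm-sharp}
There is a uniformly convex $C^2$ domain $D\subset\R^2$ and a function $g\in C^\infty(\T^2)$ with the following property. For every $\eta>0$ there is a scalar equation $(m=1)$ satisfying our assumptions such that, with $\phi=1$,
\[
\|u_{\e_j}-u_0\|_{L^2(D)}\ge\e_j^{1/3+\eta}\qquad\text{along a sequence }\e_j\to0.
\]
\end{theorem}

\begin{remark}
Smooth data $g(x,x/\e)$ are covered by expansion in a Fourier series in $x$. Linear elasticity is covered too: adding to the quadratic form a small multiple of the null Lagrangian $(\operatorname{tr}Q)^2-\operatorname{tr}(Q^2)$ makes it elliptic in the above sense and does not change the operator.
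\end{remark}

Theorem \ref{thm-convex} is a case of an estimate valid in every $C^{1,1}$ domain, where the geometry enters through a single function of the normal.

\begin{definition}
The \emph{resonance function} of $n\in\Ss^{d-1}$ at scale $\e$ is
\begin{equation}\label{res}
r_\e(n)=\max_{\xi\in\Z^d\setminus\{0\}}\min\Big\{\frac1{|\xi|},\ \frac{\e^{1/2}}{|\xi|^{1/2}|P_n\xi|}\Big\}.
\end{equation}
\end{definition}

We have $\e^{1/2}\le r_\e\le1$, and $r_\e$ is nondecreasing in $\e$. It tends to zero with $\e$ exactly when $n\notin\R\Z^d$.

\begin{theorem}\label{thm-general}
Let $D$ be any bounded $C^{1,1}$ domain and $0<\eta<1$. Then
\begin{equation}\label{general}
\|u_\e-u_0\|_{L^2(D)}\le C\big(\e^\gamma+\|r_\e\circ n\|_{L^p(\partial D)}\big)^{1-\eta}\|\phi\|_{W^{1,\infty}}\|g\|_{H^1(\T^d)}.
\end{equation}
In particular $u_\e\to u_0$ if almost all normals of $\partial D$ are irrational, and the estimate of Theorem \ref{thm-convex} holds for almost every rotation of $D$.
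\end{theorem}

Thus the slow convergence of \cite{A}, which is produced by a rotation of the domain, occurs only for a null set of rotations, even when the operator is rough and oscillates. The next theorem shows that the data in \eqref{limit} belong to $H^{1/2}(\partial D)$, so that $u_0$ is an ordinary weak solution.

\begin{theorem}\label{thm-tail}
For all distinct $n,n'\in\Ss^{d-1}$, with $C=C(d,m,\lambda)$,
\[
|\mu_n[g]-\mu_{n'}[g]|\le C|n-n'|\log^2\!\big(4/|n-n'|\big)\|g\|_{H^1(\T^d)}.
\]
\end{theorem}

Finally, we return to the question of first order corrections \cite{SV}, \cite{MV}, which motivates the study of \eqref{problem}. For smooth coefficients it is treated in \cite{GM2}, \cite{P2}, \cite{Z2}.

\begin{cor}\label{cor}
Let $D$ be smooth and uniformly convex, $F\in C^\infty(\overline D;\R^m)$, and let $w_\e,w_0\in H^1_0(D)$ solve $-\nabla\cdot A(x/\e)\nabla w_\e=F$ and $-\nabla\cdot A^0\nabla w_0=F$. There is $w_1$, independent of $\e$, such that for every $\eta>0$
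\[
\|w_\e-w_0-\e\chi_{\nabla w_0}(\cdot/\e)-\e w_1\|_{L^2(D)}=O(\e^{1+\gamma-\eta}).
\]
If $\lambda_0$ is a simple Dirichlet eigenvalue of the homogenized operator, then the eigenvalue converging to it satisfies $\lambda_\e=\lambda_0+\e\lambda_1+O(\e^{1+\gamma-\eta})$, with $\lambda_1$ independent of $\e$.
\end{cor}

Let us explain what replaces smoothness. Moving the boundary of a halfspace by $\tau$ changes the boundary layer by $O(\tau)$ in the squared energy norm, on average over the position of the hyperplane (Lemma \ref{lem-shift}). We may therefore replace a piece of $\partial(\e^{-1}D)$ of diameter $L$ by a stack of parallel hyperplanes of thickness about $\e L^2$. If the normal is not resonant, this stack covers the torus almost uniformly, and so it averages every \emph{integrable} periodic function (Lemma \ref{lem-average}). A duality argument makes the total error quadratic in the energy norm, hence proportional to the thickness.

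Several ingredients have earlier sources. The lifting of the halfspace problem to a cylinder is from \cite{GM1}, \cite{GM2}. Boundary pieces adapted to the arithmetic of the normal are used in \cite{AKMP}, \cite{SZ1}. Integer translations as a substitute for Rellich identities go back to Dahlberg and to Kenig and Shen, see \cite{KS}. Thickening a surface before applying Poisson summation is the classical method of lattice point theory, see \cite{H}. The proof of Theorem \ref{thm-sharp} combines curves of the type found by Jarn\'{\i}k \cite{J} with the singular coefficients of Meyers \cite{M}.

\section{Preliminaries on boundary layer problems}\label{sec-prelim}

In this section we construct boundary layers and their tails by energy methods. We use the form of the lifted problem in which the coefficients do not depend on the depth, cf. \cite{Mo}. No constant in this section depends on the unit vector $n$.

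For $\R^m$-valued functions of $(\theta,t)\in\T^d\times\R$ put
\[
\nabla_nU=\nabla_\theta U+\partial_tU\otimes n,\qquad b(U,W)=\int_{t>0}A(\theta)\nabla_nU\cdot\nabla_nW .
\]
For an interval $I$, let $\|\cdot\|_I$ be the $L^2$ norm over $\T^d\times I$. Let $X$ be the space of $U\in L^2_{\rm loc}$ which vanish for $t<0$ and have $\nabla_nU\in L^2$. Hardy's inequality on the lines $t\mapsto(\theta+tn,t)$ gives $\|U/t\|\le2\|\nabla_nU\|$. Hence $X$ is a Hilbert space, and its elements with bounded support are dense. We call $U$ a \emph{solution for $t>\tau$} if $b(U,W)=0$ for all $W\in X$ which have bounded support and vanish for $t<\tau$. If $\nabla_nU$ is square integrable over $t>0$, the support of $W$ need not be bounded.

The \emph{slices} of $U$ are $U^s(y)=U(y,y\cdot n-s)$. In the variables $(y,s)$ the operator $\nabla_n$ becomes $\nabla_y$. So if $U,\nabla_nU\in L^2_{\rm loc}$, then $U^s\in H^1_{\rm loc}(\R^d)$ and $\nabla U^s=(\nabla_nU)^s$ for a.e.\ $s$. If $U$ is also a solution for $t>0$, then $\nabla\cdot A\nabla U^s=0$ in $\Omega_{n,s}$ for a.e.\ $s$. This is seen by testing with periodizations of smooth functions of $(y,s)$ compactly supported in $\{y\cdot n>s\}$.

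The \emph{boundary layer} $V=V[g]$ is the unique solution for $t>0$ such that $V-\zeta(t)g\in X$. Note that $V=g(\theta)$ for $t<0$, and $\|\nabla_nV\|_{(0,\infty)}\lesssim\|g\|_{H^1}$. Put $E_n(g,g')=b(V[g],V[g'])$. For $q\in\R^m$ and $Q=q\otimes n$, the function
\begin{equation}\label{Psi}
\Psi[q]=t_+q+\chi_Q(\theta)-V[\chi_Q]
\end{equation}
is a solution for $t>0$ and vanishes for $t<0$. We define $\mu_n[g]\in\R^m$ by requiring that for all $q$
\begin{equation}\label{mu-def}
A^0(\mu_n[g]\otimes n)\cdot Q=-b(\zeta g,\Psi[q])=\int_{\T^d}(g\otimes n)\cdot A(Q+\nabla\chi_Q)+E_n(g,\chi_Q).
\end{equation}
The second equality follows from \eqref{Psi} and the equation for $\chi_Q$. This is the weak form of the formula known for smooth data \cite{P1}, \cite{AKMP}, \cite{Mo}. Clearly $\mu_n$ is linear, it fixes constants, and $|\mu_n[g]|\lesssim\|g\|_{H^1}$.

Our first observation concerns the differences $\Delta_\tau U(\theta,t)=U(\theta,t-\tau)-U(\theta,t)$.

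\begin{lem}\label{lem-shift}
For $\tau>0$ we have $\Delta_\tau V\in X$ and $b(\Delta_\tau V,\Delta_\tau V)=\tau\int_{\T^d}A\nabla g\cdot\nabla g$. In particular
\[
\|\nabla_n\Delta_\tau V\|^2\lesssim\tau\|g\|_{H^1}^2,\qquad\|\nabla_n\Delta_\tau\Psi[q]\|^2\lesssim\tau|q|^2 .
\]
\end{lem}

\begin{proof}
The function $V+\Delta_\tau V$ equals $g$ for $t<\tau$ and is a translate of $V$ for $t>\tau$. Its energy in $t>0$ is therefore $\tau\int A\nabla g\cdot\nabla g+b(V,V)$. By symmetry and $b(V,\Delta_\tau V)=0$, it is also $b(V,V)+b(\Delta_\tau V,\Delta_\tau V)$. The bound for $\Psi$ follows from \eqref{Psi}.
\end{proof}

The next lemma takes the place of the maximum principle.

\begin{lem}\label{lem-bounded}
If $U\in X$ is a solution for $t>1$, then for $T\ge1/2$
\[
\|U\|^2_{(0,T)}\lesssim T\|\nabla_nU\|^2,\qquad\|\nabla_nU\|^2_{(T,\infty)}\lesssim T^{-1}\|\nabla_nU\|^2 .
\]
\end{lem}

\begin{proof}
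Let $f\in L^2$ be supported in $0<t<T$, and let $w\in X$ satisfy $b(w,W)=\int f\cdot W$ for all $W\in X$. By Hardy's inequality $\|\nabla_nw\|\lesssim T\|f\|$. Choose $k\in\Z^d$ with $|k|\lesssim1$ and $\tau:=k\cdot n\ge2$. Since $w(\theta,t-\tau)=w(\theta-k,t-k\cdot n)$, we have $\|\Delta_\tau w\|\le|k|\,\|\nabla_nw\|$. Translation in $t$ preserves the energy of $w$, so by symmetry
\[
b(\Delta_\tau w,\Delta_\tau w)=-2b(w,\Delta_\tau w)=-2\int f\cdot\Delta_\tau w\lesssim T\|f\|^2 .
\]
As $\Delta_\tau w=-w$ for $t<2$, this gives $\|\nabla_nw\|_{(0,2)}^2\lesssim T\|f\|^2$. The equation for $U$ now yields
\[
\int f\cdot U=b(w,U)=b(\zeta(t/2)w,U)\lesssim T^{1/2}\|f\|\,\|\nabla_nU\|,
\]
which is the first claim. The second is trivial for $T\le2$. For $T>2$ it follows from the first by testing with $(1-\zeta(t/T))^2U$.
\end{proof}

We can now quantify the convergence to the tail.

\begin{lem}\label{lem-decay}
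Let $\|g\|_{H^1}\le1$, $\mu=\mu_n[g]$, and $0<r\le1\le\Lambda$. Assume that $\Lambda|\xi||P_n\xi|^2\ge1$ for all $\xi\in\Z^d$ with $0<|\xi|<1/r$. Then for $T\ge1$
\[
\|V-\mu\|^2_{(0,T)}+\|t\nabla_nV\|^2_{(0,T)}\lesssim\min\{T,\ \Lambda\log(2/r)+rT\}.
\]
\end{lem}

\begin{proof}
Testing with $t_+^2\zeta(t/2T)^2(V-\mu)$ gives $\|t\nabla_nV\|_{(0,T)}\lesssim\|V-\mu\|_{(0,2T)}$, so only the first term needs to be estimated. The bound by $T$ is Lemma \ref{lem-bounded} for $V-\zeta g$. For the other bound we expand $V$ in a Fourier series in $\theta$, and denote its mean by $\overline V(t)$.

\step{Step 1. Non-zero frequencies.} Since $\nabla_nV$ controls the tangential gradient $P_n\nabla_\theta V$, the frequencies with $|P_n\xi|\ge1/2$ contribute $O(1)$ to $\|V-\overline V\|^2_{(0,T)}$. Split the other non-zero frequencies into dyadic blocks $K\le|\xi|<2K$, and put $\tau=1/(4K)$. In such a block $\sqrt3/8\le|\tau\xi\cdot n|\le1/2$, so $|e^{2\pi i\tau\xi\cdot n}-1|\ge1$. Hence the Fourier coefficients of $V$ in the block are dominated by those of
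\[
V(\theta+\tau n,t)-V(\theta,t)=\Delta_\tau V+\big[V(\theta+\tau n,t)-V(\theta,t-\tau)\big].
\]
The bracket is an increment in the direction $(n,1)$. Its squared norm over $t>0$ is $O(\tau^2)$, which is summable in $K$.

If $2K\le1/r$, then $|P_n\xi|^{-2}\le2K\Lambda$ in the block, and $\Delta_\tau V$ contributes at most $CK\Lambda\|\nabla_n\Delta_\tau V\|^2\lesssim\Lambda$ by Lemma \ref{lem-shift}. For the remaining blocks, Lemmas \ref{lem-shift} and \ref{lem-bounded} give $\|\Delta_\tau V\|^2_{(0,T)}\lesssim T/K$. Summing over $K$,
\begin{equation}\label{nonzero}
\|V-\overline V\|^2_{(0,T)}\lesssim\Lambda\log(2/r)+rT .
\end{equation}

\step{Step 2. The mean.} Let $\rho(t)$ be Lipschitz, equal to $1$ for $t\le0$ and to $0$ for large $t$. Put $Q=q\otimes n$ and $\Xi=t_+q+\chi_Q$. In \eqref{mu-def} we may replace $\zeta g$ by $\rho V$. Moreover $b(\rho V,V[\chi_Q])=E_n(g,\chi_Q)=b(V,\rho\Xi)$. Therefore
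\[
A^0(\mu\otimes n)\cdot Q=b(V,\rho\Xi)-b(\rho V,\Xi)=\int\rho'(t)\big[A\nabla_nV\cdot(\Xi\otimes n)-(V\otimes n)\cdot A(Q+\nabla\chi_Q)\big].
\]
Testing the equation for $V$ with functions of $t$ alone shows that $\int_{\T^d}A\nabla_nV\cdot Q\,d\theta=0$ for a.e.\ $t>0$. Since $\rho$ is arbitrary, for a.e.\ $t>0$ we obtain
\[
A^0\big((\mu-\overline V(t))\otimes n\big)\cdot Q=\int_{\T^d}\big[((V-\overline V)\otimes n)\cdot A(Q+\nabla\chi_Q)-A\nabla_nV\cdot(\chi_Q\otimes n)\big]d\theta .
\]
Thus $\|\mu-\overline V\|_{(0,T)}\lesssim\|V-\overline V\|_{(0,T)}+1$, and \eqref{nonzero} completes the proof.
\end{proof}

\begin{remark}
If $n$ is irrational, the hypothesis of the lemma holds for every $r$ with some $\Lambda$. Hence $T^{-1}\|V-\mu\|^2_{(0,T)}\to0$. This justifies calling $\mu_n[g]$ the tail, and identifies it with the tail of \cite{GM2} when the data are smooth and $n$ is Diophantine.
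\end{remark}

\section{Regularity of boundary layer tails}

Here we prove Theorem \ref{thm-tail}. The boundary layer for $n$ is not an admissible competitor for $n'$, because $\partial_tV$ need not be square integrable. We regularize it in $t$, more strongly at greater depth.

\begin{proof}[Proof of Theorem \ref{thm-tail}]
We may assume that $\vartheta:=|n-n'|\le1/2$. Choose an integer $J\ge1$ with $2^{-J}$ comparable to $\vartheta$. By \eqref{mu-def}, polarization, and the symmetric roles of $n$ and $n'$, it suffices to show that
\begin{equation}\label{E-goal}
E_{n'}(g,g)\le E_n(g,g)+CJ^2\vartheta\qquad\text{if }\|g\|_{H^1}=1 .
\end{equation}

\step{Step 1. A competitor.} Let $V$ be the boundary layer for $n$. Put $\kappa_j(\tau)=2^j\kappa(2^j\tau)$ and
\[
S_j=\int\kappa_j(\tau)\Delta_\tau V\,d\tau,\qquad U_0=V+S_0-\zeta g,\qquad U_j=S_j-S_{j-1}\quad(1\le j\le J).
\]
Note that $\partial_t(V+S_j)=\int\kappa_j'\,\Delta_\tau V\,d\tau$. By Lemma \ref{lem-shift}, both $U_j$ and $2^{-j}\partial_tU_j$ belong to $X$, are solutions for $t>1$, and have energy $O(2^{-j})$. So Lemma \ref{lem-bounded} applies to them. Define
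\[
Z_j=\zeta(2^{j-J}t)U_j,\qquad Z=\zeta g+\sum_{j=0}^JZ_j .
\]
Lemma \ref{lem-bounded} gives $\|\nabla_n(U_j-Z_j)\|^2\lesssim2^{-J}$. Since $V+S_J=\zeta g+\sum U_j$, we get $\|\nabla_n(Z-V)\|^2\lesssim J^2\vartheta$. By orthogonality,
\begin{equation}\label{Z-energy}
b(Z,Z)\le E_n(g,g)+CJ^2\vartheta .
\end{equation}

\step{Step 2. Changing the normal.} Let $I_0=(0,1)$ and $I_k=(2^{k-1},2^k)$ for $1\le k\le J$. By Lemma \ref{lem-bounded},
\[
\|Z_j\|_{I_k}+2^{-j}\|\partial_tZ_j\|_{I_k}\lesssim2^{(k-j)/2},\qquad
\|\nabla_nZ_j\|_{I_k}+2^{-j}\|\partial_t\nabla_nZ_j\|_{I_k}\lesssim2^{-(k+j)/2}.
\]
As $Z_j=0$ for $t>2^{J-j}$, it follows that $\|\partial_tZ\|\lesssim J2^{J/2}$. For a unit vector $e$ we also have
\[
\Big|\int A\nabla_nZ_j\cdot(\partial_tZ_l\otimes e)\Big|\lesssim J2^{-|j-l|/2}.
\]
For $l\le j$ this is the Cauchy--Schwarz inequality on each $I_k$. For $l>j$ we first integrate by parts in $t$, which is possible because $A$ does not depend on $t$. The same integration by parts bounds the term with $\zeta g$ in place of $Z_j$ by $C2^{-l/2}$, and $\int A\nabla_nZ\cdot(\zeta'g\otimes e)=O(1)$. Hence $\int_{t>0}A\nabla_nZ\cdot(\partial_tZ\otimes e)=O(J^2)$.

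Now $\nabla_{n'}Z=\nabla_nZ+\partial_tZ\otimes(n'-n)$, so $Z$ is admissible for $n'$, and
\[
E_{n'}(g,g)\le b(Z,Z)+C\vartheta J^2+C\vartheta^2J^22^J .
\]
With \eqref{Z-energy} this proves \eqref{E-goal}.
\end{proof}

\section{Averaging along the boundary}\label{sec-average}

We now cut the boundary into pieces on which integrable periodic functions can be averaged. Let $D$ be a bounded $C^{1,1}$ domain, fix $0<\eta<1$, and put $R=1/\e$ and $D_R=RD$. We take $R$ large; for bounded $R$ the estimate \eqref{general} follows from the energy inequality. For $y\in\partial D_R$ write $r(y)=r_\e(n(y))$.

We first note that
\begin{equation}\label{r-lip}
|r_\e(n)^{1/2}-r_\e(n')^{1/2}|\le R^{1/2}|n-n'| .
\end{equation}
Indeed, $1/r_\e(n)=\min_\xi\max\{|\xi|,(R|\xi|)^{1/2}|P_n\xi|\}$. Let $r=r_\e(n)$. The minimizer for $n$ has $|\xi|\le1/r$, and using it for $n'$ gives $1/r_\e(n')\le r^{-1}(1+2(R/r)^{1/2}|n-n'|)$. Since $(1+x)^{-1/2}\ge1-x/2$, we get \eqref{r-lip}.

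Consequently $L(y)=c_0(Rr(y))^{1/2}$ has Lipschitz constant at most $1/100$ on $\partial D_R$ if $c_0=c_0(D)\le1$ is small. By Vitali's lemma there are points $y_i\in\partial D_R$ such that, with $L_i=L(y_i)$, the balls $B(y_i,L_i)$ cover $\partial D_R$ and the balls $B(y_i,L_i/5)$ are disjoint. The balls $B_i=B(y_i,10L_i)$ have bounded overlap, and intersecting ones have comparable radii. Choose $\varphi_i\in C_c^\infty(B(y_i,2L_i))$ with $|\nabla^k\varphi_i|\le C_kL_i^{-k}$ and $\sum\varphi_i=1$ near $\partial D_R$. Put
\begin{gather*}
n_i=n(y_i),\qquad t_i(y)=(y-y_i)\cdot n_i,\qquad r_i=r(y_i),\qquad\delta_i=r_i^{1-\eta},\\
H_i=\min\{L_i,10/r_i\},\qquad\omega_i=\delta_iL_i^{d-1}.
\end{gather*}
Then $R^{-1/2}\le r_i\le\delta_i\le1$ and $10\le H_i\le L_i\le R^{1/2}$. For small $c_0$, the set $D_R\cap B_i$ lies above a graph over the tangent plane, and
\begin{equation}\label{flat}
|t_i|\le r_i/2\qquad\text{on }\partial D_R\cap B_i .
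\end{equation}
We will work in the boxes
\[
K_i=\{|P_{n_i}(y-y_i)|<2L_i,\ -1<t_i<H_i\},\qquad
K_i(h)=\{|P_{n_i}(y-y_i)|<3L_i,\ -1<t_i<h\},
\]
and write $K_i'=K_i(2H_i)$.

When $i$ is fixed we drop it from the notation, except in $t_i$, $B_i$ and the boxes, and we use Section \ref{sec-prelim} with $n=n_i$. Slices are now measured from $y_i$, that is, $F^s(y)=F(y,t_i(y)-s)$. By $\langle\cdot\rangle$ we denote the average in $s$ with the density $\varrho(s)=\delta^{-1}\kappa(s/\delta-1)$, which is supported in $(\delta,2\delta)$. The definition \eqref{res} gives
\begin{equation}\label{dioph}
r^2R\,|\xi||P_n\xi|^2\ge1\qquad\text{for }\xi\in\Z^d,\ 0<|\xi|<1/r .
\end{equation}

\begin{lem}\label{lem-average}
Let $\psi\in C_c^\infty(B_i)$ satisfy $|\nabla^k\psi|\le C_kL^{-k}$ for all $k\ge0$, and put $\overline\psi(t)=\int\psi(y)\varrho(t_i(y)-t)\,dy$. Then for every $F\in L^1(\T^d\times\R)$
\begin{equation}\label{average}
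\Big|\Big\langle\int_{\R^d}\psi F^s\Big\rangle-\int_{\T^d\times\R}\overline\psi(t)F\Big|\lesssim rL^{d-1}\|F\|_{L^1}.
\end{equation}
In particular $\big\langle\int_{K_i'}|F^s|\big\rangle\lesssim L^{d-1}\|F\|_{L^1}$.
\end{lem}

\begin{proof}
By Fubini's theorem the average equals $\int FW$, where $W(\cdot,t)$ is the periodization of $y\mapsto\psi(y)\varrho(t_i(y)-t)$. The mean of $W(\cdot,t)$ is $\overline\psi(t)=O(L^{d-1})$. A tangential derivative of the periodized function costs a factor $1/L$, and any derivative costs at most $1/\delta$. So for every $N$ the other Fourier coefficients of $W(\cdot,t)$ are at most
\[
C_NL^{d-1}\min\{1,\ (L|P_n\xi|)^{-N},\ (\delta|\xi|)^{-N}\}.
\]
If $r=1$, their sum is $O(L^{d-1})$. Let $r<1$. For $0<|\xi|\le r^{-1+\eta/2}$, condition \eqref{dioph} gives $L|P_n\xi|\ge c_0r^{-\eta/4}$. For larger $\xi$ we have $\delta|\xi|\ge r^{-\eta/2}$. Hence the sum is at most $C_NL^{d-1}r^{-d+N\eta/4}$. Taking $N$ large we get $|W-\overline\psi|\lesssim rL^{d-1}$ everywhere, which proves \eqref{average}. For the last claim take $\psi\ge0$ equal to $1$ on $K_i'$.
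\end{proof}

\section{Boundary value homogenization}

In this section we prove the upper bounds. We keep the setting of Section \ref{sec-average}, and write $a(u,w)=\int_{D_R}A\nabla u\cdot\nabla w$. Elements of $H^1_0(D_R)$ are extended by zero.

\subsection{Local boundary layers}

Fix $i$ and $g\in H^1(\T^d)$, let $\mu=\mu_{n_i}[g]$, and set
\[
Y^s=Y_i^s[g]=\varphi_i\,\zeta(t_i/H)\,(V[g]-\mu)^s,\qquad\delta<s<2\delta .
\]
By \eqref{flat}, within $B_i$ the domain $D_R$ lies between the halfspaces $\{t_i>s\}$ and $\{t_i>s-3\delta\}$. Thus $V^s$ has the right boundary values, in the sense that
\begin{equation}\label{Y-trace}
Y^s-\varphi_i(g-\mu)\in H^1_0(D_R),
\end{equation}
while $V^{s-3\delta}$ solves the equation in $D_R\cap B_i$. Lemma \ref{lem-shift} says that these two functions are close.

\begin{lem}\label{lem-local}
There is $e(s)\ge0$ with $\langle e^2\rangle\lesssim\omega\|g\|^2_{H^1}$ such that the following hold, the first two for a.e.\ $s\in(\delta,2\delta)$.
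\begin{itemize}
\item[(i)] $\|(V-\mu)^s\|_{K_i'}\le He(s)$.
\item[(ii)] $|a(Y^s,w)|\lesssim e(s)\|\nabla w\|_{K_i}$ for all $w\in H^1(B_i)$ vanishing outside $D_R$.
\item[(iii)] $|\langle a(Y^s,\Psi[q]^s)\rangle|\lesssim\omega|q|\,\|g\|_{H^1}$ for all $q\in\R^m$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\|g\|_{H^1}=1$ and $U=(V-\mu)^s$. Define
\[
e(s)^2=\int_{K_i'}|\nabla(V^s-V^{s-3\delta})|^2+H^{-2}\big(|U|^2+(1+t_i)^2|\nabla U|^2\big),
\]
so that (i) holds. Note that $V^s-V^{s-3\delta}=(\Delta_{3\delta}V)^{s-3\delta}$. We apply Lemma \ref{lem-average}, then Lemma \ref{lem-shift}, and Lemma \ref{lem-decay} with $\Lambda=r^2R\ge1$, as \eqref{dioph} permits. This gives
\[
\langle e^2\rangle\lesssim L^{d-1}\Big(\delta+H^{-2}\min\{H,\ r^2R\log(2/r)+rH\}\Big).
\]
If $H=10/r$, the first entry of the minimum bounds the last term by $r$. If $H=L$, the second entry bounds it by $Cr\log(2/r)\lesssim\delta$. Hence $\langle e^2\rangle\lesssim\omega$.

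For (ii) put $\psi=\varphi_i\zeta(t_i/H)$, so $|\nabla\psi|\lesssim1/H$. Since $V^{s-3\delta}$ solves the equation near the support of $\psi w$,
\[
a(\psi U,w)=a(V^s-V^{s-3\delta},\psi w)+\int A(U\otimes\nabla\psi)\cdot\nabla w-\int A\nabla U\cdot(w\otimes\nabla\psi).
\]
Hardy's inequality on normal segments gives $\|w/(1+t_i)\|_{K_i}\le2\|\nabla w\|_{K_i}$, and in particular $\|w\|_{K_i}\lesssim H\|\nabla w\|_{K_i}$. So each of the three terms is $O(e(s)\|\nabla w\|_{K_i})$.

For (iii) let $\Psi=\Psi[q]$ and $Z=\zeta(t)(g-\mu)$. The function $\Psi^s$ vanishes for $t_i<s$ and solves the equation for $t_i>s$, and $Y^s=\varphi_iZ^s$ for $t_i<s$. Therefore
\[
a(Y^s,\Psi^s)=\int\varphi_i\,(\nabla_nZ\cdot A\nabla_n\Psi)^s+\sum_{k=1}^d\int\partial_k\varphi_i\,\big((Z\otimes e_k)\cdot A\nabla_n\Psi\big)^s,
\]
where $e_k$ is the standard basis of $\R^d$. The lifted densities here are supported in $0\le t\le1$ and have $L^1$ norm $O(|q|)$. Integration by parts shows that $\overline{\nabla\varphi_i}=n\,(\overline{\varphi_i})'$. Hence, by \eqref{average},
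\[
\langle a(Y^s,\Psi^s)\rangle=b(\overline{\varphi_i}Z,\Psi)+O(rL^{d-1}|q|).
\]
The function $(\overline{\varphi_i}(t_+)-\overline{\varphi_i}(0))Z$ belongs to $X$ and has bounded support, so $b(\overline{\varphi_i}Z,\Psi)=\overline{\varphi_i}(0)\,b(Z,\Psi)$. This is zero by \eqref{mu-def}, because $\mu_n[g-\mu]=0$.
\end{proof}

\subsection{The dual solution}

Let $f\in L^2(D_R;\R^m)$ have norm one, and let $v,v_0\in H^1_0(D_R)$ solve
\begin{equation}\label{dual}
-\nabla\cdot A\nabla v=f,\qquad-\nabla\cdot A^0\nabla v_0=f .
\end{equation}
We extend $f$ and $v$ by zero. By $H^2$ regularity, $v_0$ has an extension to $\R^d$ with
\begin{equation}\label{H2}
\|\nabla^2v_0\|\lesssim1,\qquad\|\nabla v_0\|\lesssim R .
\end{equation}
Put $\alpha_i=\|\nabla^2v_0\|_{B_i}+\|f\|_{B_i}$, so that $\sum\alpha_i^2\lesssim1$. Let $\nu_i^2$ be the mean of $|\nabla v_0|^2$ over $\Gamma_i=\partial D_R\cap B(y_i,L_i)$. Let $q_i$ be the mean of the inward normal derivative of $v_0$ over $\Gamma_i$, so $|q_i|\le\nu_i$. Finally set
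\[
\cN=\|(r_\e\circ n)^{1-\eta}\|_{L^p(\partial D)}\gtrsim R^{-(1-\eta)/2}.
\]
The trace of $H^1(D)$ embeds in $L^{2p'}(\partial D)$, where $p'=p/(p-1)$; this dictates our choice of $p$ for $d\ge3$. Since $r$ is comparable to $r_i$ on $\Gamma_i$, H\"older's inequality and \eqref{H2} give
\begin{equation}\label{sums}
\sum\omega_i\lesssim R^{d-1}\cN,\qquad\sum\omega_i\nu_i^2\lesssim\int_{\partial D_R}r^{1-\eta}|\nabla v_0|^2\lesssim R\cN .
\end{equation}

We need a Lipschitz substitute for the tails. Put $\ell=R^{-1}\log^2R$. For $\|g\|_{H^1}\le1$ and $y,z\in\partial D_R$, Theorem \ref{thm-tail} gives $|\mu_{n(y)}[g]-\mu_{n(z)}[g]|\le C\ell(1+|y-z|)$. Define $\tilde\mu[g](y)=\min_{z\in\partial D_R}\{\mu_{n(z)}[g]+C\ell|y-z|\}$, componentwise. Then
\begin{equation}\label{mu-tilde}
|\nabla\tilde\mu[g]|\lesssim\ell,\qquad|\tilde\mu[g]-\mu_{n(\cdot)}[g]|\lesssim\ell\ \text{ on }\partial D_R,\qquad|\tilde\mu[g]-\mu_{n_i}[g]|\lesssim\ell L_i\ \text{ on }B_i,
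\end{equation}
and $|\tilde\mu[g]|\lesssim\log^2R$ in $D_R$. We define $\tilde\mu[\chi_Q]$ in this way for $Q$ in a basis, and extend it linearly in $Q$.

The next proposition says that in $K_i$ the function $v$ is close to a halfspace solution. We write $\Psi_i$ for $\Psi[q_i]$ with $n=n_i$.

\begin{prop}\label{prop-dual}
There are $\beta_i\ge\omega_i^{1/2}|q_i|$ with $\sum\beta_i^2\lesssim R\cN$ such that
\[
\big\langle\|\nabla(v-\Psi_i^s)\|^2_{K_i}\big\rangle^{1/2}\lesssim\beta_i+(H_iL_i)^{1/2}\alpha_i .
\]
\end{prop}

\begin{proof}
Let $G$ be the convolution of $\nabla v_0$ with a standard mollifier supported in $B(0,1)$, and write $\chi[G](y)=\chi_{G(y)}(y)$. The standard estimates for these functions are collected in the Appendix. Put $Q_i=q_i\otimes n_i$, $\mu^i=\mu_{n_i}[\chi_{Q_i}]$, and
\[
\Theta(y)=\chi[G](y)-\tilde\mu[\chi_{G(y)}](y),\qquad\Theta_i=\Theta-(\chi_{Q_i}-\mu^i).
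\]

\step{Step 1. Freezing the gradient.} Let $1\le h\le2H_i$. On a hyperplane section of $B(y_i,5L_i)$, and on $\Gamma_i$, the trace and Poincar\'e inequalities bound the $L^2$ distance of $\nabla v_0$ from its mean over $B_i$ by $CL_i^{1/2}\alpha_i$. On $\Gamma_i$ we have $\nabla v_0=\partial_nv_0\otimes n$ and $|n-n_i|\lesssim L_i/R$. So the mean of $\nabla v_0$ over $\Gamma_i$ is within $C\ell L_i\nu_i$ of $Q_i$. Note also that
\[
(\ell L_i)^2h\lesssim r_i^{3/2}R^{-1/2}\log^4R\lesssim\delta_i .
\]
Integrating over the sections parallel to the tangent plane, we obtain
\begin{equation}\label{freeze}
\|\nabla v_0-Q_i\|_{K_i(h)+B(0,1)}\lesssim(hL_i)^{1/2}\alpha_i+\omega_i^{1/2}\nu_i .
\end{equation}
Now $\Theta_i=\chi[G-Q_i]-\tilde\mu[\chi_{G-Q_i}]+(\mu^i-\tilde\mu[\chi_{Q_i}])$. Hence \eqref{freeze}, \eqref{mu-tilde} and \eqref{smoothing} give
\begin{equation}\label{Theta}
\|\Theta_i\|_{H^1(K_i(h))}\lesssim(hL_i)^{1/2}\alpha_i+\omega_i^{1/2}\nu_i .
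\end{equation}
On $\partial D_R\cap B_i$ we have $|v_0-t_iq_i|\le r_i\nu_i$ by \eqref{flat}. Integrating along normal segments and using \eqref{freeze},
\begin{equation}\label{v0}
H_i^{-1}\|v_0-t_iq_i\|_{K_i'\cap D_R}\lesssim(H_iL_i)^{1/2}\alpha_i+\omega_i^{1/2}\nu_i .
\end{equation}

\step{Step 2. A global approximation.} For each $j$ apply Lemma \ref{lem-local} to the data $\chi_{Q_j}$. Fix a value $s_j$ for which (i) and (ii) hold with $e(s_j)\lesssim\omega_j^{1/2}\nu_j$, and put $Y_j=Y_j^{s_j}[\chi_{Q_j}]$. Define
\[
w=v-v_0-\Theta+\sum_j\big(Y_j+\varphi_j\zeta(t_j/4)\Theta_j\big).
\]
By \eqref{Y-trace} the sum has the same trace as $\Theta$, so $w\in H^1_0(D_R)$. We estimate $a(w,w)$ term by term. For $v-v_0-\chi[G]$ we use Lemma \ref{lem-app}(i). The gradient of $\tilde\mu[\chi_G]$ has norm $O(\log^2R)$ in $L^2(D_R)$, by \eqref{H2} and \eqref{mu-tilde}. For $Y_j$ we use Lemma \ref{lem-local}(ii), and for $\Theta_j$ we use \eqref{Theta} with $h=4$. By bounded overlap, $L_j\le R^{1/2}$ and \eqref{sums},
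\begin{equation}\label{w}
\|\nabla w\|^2\lesssim\log^4R+\sum_j(L_j\alpha_j^2+\omega_j\nu_j^2)\lesssim R\cN .
\end{equation}

\step{Step 3. Localization.} Set
\[
\beta_i=\|\nabla w\|_{K_i'}+\sum_{j:\ B_j\cap B_i\ne\emptyset}\big(L_j^{1/2}\alpha_j+\omega_j^{1/2}\nu_j\big).
\]
Then $\sum\beta_i^2\lesssim R\cN$ by \eqref{w}. In $K_i'\cap D_R$ we have, by \eqref{Psi},
\begin{multline*}
v-\Psi_i^s=w+(v_0-t_iq_i)+\Theta_i-\sum_j\big(Y_j+\varphi_j\zeta(t_j/4)\Theta_j\big)\\
+\big(t_i-(t_i-s)_+\big)q_i+(V[\chi_{Q_i}]-\mu^i)^s .
\end{multline*}
Here $\|w\|_{K_i'}\lesssim H_i\|\nabla w\|_{K_i'}$ and $|t_i-(t_i-s)_+|\le2\delta_i$. The other terms are covered by \eqref{Theta}, \eqref{v0} and Lemma \ref{lem-local}(i), since $H_j$ is comparable to $H_i$ for intersecting balls. Thus
\begin{equation}\label{L2-close}
H_i^{-1}\big\langle\|v-\Psi_i^s\|^2_{K_i'}\big\rangle^{1/2}\lesssim\beta_i+(H_iL_i)^{1/2}\alpha_i .
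\end{equation}
The function $v-\Psi_i^s$ vanishes in $B_i\setminus D_R$, and $\Psi_i^{s-3\delta_i}$ solves the homogeneous equation in $D_R\cap B_i$. Caccioppoli's inequality therefore gives
\[
\|\nabla(v-\Psi_i^s)\|_{K_i}\lesssim H_i^{-1}\|v-\Psi_i^s\|_{K_i'}+H_i\|f\|_{K_i'}+\|\nabla(\Psi_i^s-\Psi_i^{s-3\delta_i})\|_{K_i'}.
\]
By Lemmas \ref{lem-shift} and \ref{lem-average}, the last term has mean square $O(\omega_i|q_i|^2)$. Together with \eqref{L2-close} this completes the proof.
\end{proof}

\subsection{Proofs of the upper bounds}

\begin{proof}[Proof of estimate \eqref{general}]
Assume $\|g\|_{H^1}=\|\phi\|_{W^{1,\infty}}=1$. We regard $u=u_\e$, $u_0$ and $\phi$ as functions of $y=Rx$, so that $|\nabla\phi|\le1/R$. With $f,v,v_0$ as in \eqref{dual}, define for $z\in H^1(D_R)$
\[
\cJ(z)=\int_{D_R}z\cdot f-a(z,v),\qquad\cJ_0(z)=\int_{D_R}z\cdot f-A^0\nabla z\cdot\nabla v_0 .
\]
Both functionals depend only on the trace of $z$, and
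\[
\int_{D_R}(u-u_0)\cdot f=\cJ(\phi g)-\cJ_0(u_0).
\]
Write $\mu_i=\mu_{n_i}[g]$ and $\tilde\mu=\tilde\mu[g]$. On $\partial D_R$ we have
\[
\phi g=\sum_i\phi(y_i)\varphi_i(g-\mu_i)+\phi\tilde\mu+z_1,
\]
where $z_1=\sum_i\varphi_i\zeta(t_i/4)\big[(\phi-\phi(y_i))g+\phi(y_i)\mu_i-\phi\tilde\mu\big]$.

\step{Step 1. The slowly varying parts.} By \eqref{mu-tilde}, $\|z_1\|^2_{H^1(D_R)}\lesssim\sum(\ell L_i)^2L_i^{d-1}\lesssim\ell^2R^d$. In $D_R$, the function $z_1$ is supported within distance $5$ of the boundary. So Lemma \ref{lem-app}(ii) gives $|\cJ(z_1)|\lesssim\ell R^{(d+1)/2}$.

Since $|\nabla(\phi\tilde\mu)|\lesssim\ell$ in $D_R$, Lemma \ref{lem-app}(iii) gives the same bound for $\cJ(\phi\tilde\mu)-\cJ_0(\phi\tilde\mu)$. By the divergence theorem, \eqref{H2} and \eqref{mu-tilde},
\[
|\cJ_0(\phi\tilde\mu-u_0)|\lesssim\|\phi\tilde\mu-u_0\|_{\partial D_R}\|\nabla v_0\|_{\partial D_R}\lesssim\ell R^{d/2}.
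\]
All three errors are $O(R^{d/2}\cN)$.

\step{Step 2. The oscillating part.} Let $Y^s=Y_i^s[g]$. By \eqref{Y-trace}, $\cJ(\varphi_i(g-\mu_i))=\cJ(Y^s)$ for a.e.\ $s$, so we may average in $s$:
\[
\cJ(\varphi_i(g-\mu_i))=\Big\langle\int_{D_R}Y^s\cdot f-a(Y^s,v-\Psi_i^s)-a(Y^s,\Psi_i^s)\Big\rangle .
\]
We estimate these three terms by parts (i), (ii) and (iii) of Lemma \ref{lem-local}, respectively, using Proposition \ref{prop-dual} in the second. Each is at most $C\omega_i^{1/2}(\beta_i+(H_iL_i)^{1/2}\alpha_i)$. By the Cauchy--Schwarz inequality and \eqref{sums},
\[
\sum_i|\cJ(\varphi_i(g-\mu_i))|\lesssim R^{d/2}\cN+\Big(\sum_i\omega_iH_iL_i\Big)^{1/2}.
\]
If $d\ge3$, we use $H_iL_i\le L_i^2\le\delta_iR$ and $p\ge2$ to get $\sum\omega_iH_iL_i\lesssim R^d\cN^2$. If $d=2$, we use $H_i\le L_i^{2/3}(10/r_i)^{1/3}$, so that $H_iL_i\lesssim\delta_i^{1/2}R^{5/6}$. Then, by Young's inequality,
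\[
\sum\omega_iH_iL_i\lesssim R^2R^{-1/6}\cN^{3/2}\le R^2(R^{-2/3}+\cN^2).
\]

Since $f$ was arbitrary, $\|u-u_0\|_{D_R}\lesssim R^{d/2}(R^{-\gamma}+\cN)$. H\"older's inequality gives $\cN\lesssim\|r_\e\circ n\|_{L^p(\partial D)}^{1-\eta}$, and rescaling yields \eqref{general}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-convex} and \ref{thm-general}]
If $r_\e(n)>\rho$, then for some $\xi$ with $0<|\xi|<1/\rho$ the vector $n$ lies within distance $C\e^{1/2}\rho^{-1}|\xi|^{-3/2}$ of $\pm\xi/|\xi|$. The measure of the set of such $n$ is therefore at most
\[
C(\e^{1/2}/\rho)^{d-1}\sum_{0<|\xi|<1/\rho}|\xi|^{-3(d-1)/2}\lesssim(\e^\gamma/\rho)^p\log(2/\rho),\qquad0<\rho\le1 .
\]
Integrating in $\rho$ from $\e^\gamma$ to $1$ we obtain
\begin{equation}\label{sphere}
\int_{\Ss^{d-1}}r_\e^p\lesssim\e^{p\gamma}\log^2(2/\e).
\end{equation}
If the Gauss map is bi-Lipschitz, \eqref{sphere} and \eqref{general} give Theorem \ref{thm-convex}.

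For general $D$, the convergence claim follows from \eqref{general} by dominated convergence. The mean of $\|r_\e\circ n\|^p_{L^p}$ over all rotations of $D$ is a multiple of the left side of \eqref{sphere}. Hence $\sum_k2^{kp(\gamma-\eta)}\|r_{2^{-k}}\circ n\|_{L^p}^p$ is finite for almost every rotation and all $\eta>0$. Since $r_\e$ is monotone in $\e$, the last claim of Theorem \ref{thm-general} follows from \eqref{general}.
\end{proof}

\subsection{Application to first order expansions}

\begin{proof}[Proof of Corollary \ref{cor}]
We work in $D$, and constants may depend on $F$. Identity \eqref{identity}, rescaled and applied to $w_0$ and its gradient, shows that
\[
w_\e=w_0+\e\chi_{\nabla w_0}(\cdot/\e)-\e u_\e-\e z_\e .
\]
Here $u_\e$ is a finite sum of solutions of \eqref{problem}, with total data $\chi_{\nabla w_0}(x/\e)$, and $z_\e\in H^1_0(D)$ solves $\nabla\cdot A(x/\e)\nabla z_\e=\nabla\cdot\mathsf B(x/\e)\nabla^2w_0$, with $\mathsf B\in L^2(\T^d)$. Theorem \ref{thm-convex} applies to $u_\e$.

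To treat $z_\e$, let $\|f\|_{L^2(D)}=1$, and let $v,v_0,G'$ be the rescaled functions from Lemma \ref{lem-app}. Part (ii) of that lemma gives
\[
\int z_\e\cdot f=\int\mathsf B(x/\e)\nabla^2w_0\cdot\nabla v=\int\Pi(x/\e)\cdot(\nabla^2w_0\otimes G')+O(\e^{1/2}),
\]
where $\Pi\in L^1(\T^d)$ is built from $\mathsf B$ and $\nabla\chi$. Replacing $\Pi$ by its mean $\overline\Pi$ costs at most $C\e^d$ times the sum of the oscillations of $\nabla^2w_0\otimes G'$ over all cells of size $\e$. This is $O(\e)$, because $G'$ is a mollification of $\nabla v_0\in H^1$ at scale $\e$, cut off in a layer of width $O(\e)$. Therefore
\[
\int z_\e\cdot f=\int\overline\Pi\cdot(\nabla^2w_0\otimes\nabla v_0)+O(\e^{1/2}).
\]
The main term is a bounded linear functional of $f$ independent of $\e$, so it equals $\int z_0\cdot f$ for some $z_0\in L^2(D)$. The first claim follows with $w_1=-u_0-z_0$.

For the second, recall that the self-adjoint solution operators $T_\e:F\mapsto w_\e$ converge to $T_0$ in norm on $L^2(D)$, see \cite{S}. Let $F$ be the normalized eigenfunction for $\lambda_0$, which is smooth. By the first claim $\|T_\e F-\lambda_0^{-1}F\|=O(\e)$. As the eigenvalue is simple and isolated, the spectral theorem gives $\lambda_\e^{-1}=\int T_\e F\cdot F+O(\e^2)$. Since $\chi$ has mean zero, $\int\chi_{\nabla w_0}(x/\e)\cdot F=O(\e)$. Hence $\lambda_\e^{-1}=\lambda_0^{-1}+\e\int w_1\cdot F+O(\e^{1+\gamma-\eta})$.
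\end{proof}

\section{Slow convergence in the plane}

This section contains the proof of Theorem \ref{thm-sharp}. We choose coefficients for which the solution is very sensitive to the position of the boundary near each lattice point, and a domain whose dilates pass through many such points. A tiny change of $\e$ then changes $u_\e$ by almost $\e^{1/3}$.

\subsection{A domain with many lattice points}

We need the following $C^2$ version of Jarn\'{\i}k's example \cite{J}.

\begin{lem}\label{lem-Jarnik}
There is a uniformly convex $C^2$ domain with $B(0,3/4)\subset D\subset B(0,2)$, and a sequence $R_j\to\infty$, such that $\partial D_{R_j}$ contains at least $R_j^{2/3-1/j}$ points of $\Z^2$.
\end{lem}

\begin{proof}
Fix disjoint open intervals $I_j\subset(0,1)$ of polar angles. For given $j$ and large $R$, put $K=R^{1/3-1/(4j)}$. There are at least $c_jK^2\ge R^{2/3-1/j}$ primitive vectors $\xi\in\Z^2$ with $K\le|\xi|\le2K$ and polar angle in the middle third of $I_j$. Their angles are $(2K)^{-2}$-separated.

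The lines $\{y\cdot\xi=l\}$, $l\in\Z$, are $1/|\xi|$ apart, and each carries lattice points at distance $|\xi|$ from one another. So there is $k_\xi\in\Z^2$ which differs from $R\xi/|\xi|$ by at most $1/K$ in the direction of $\xi$, and by at most $2K$ in the orthogonal direction. As $K^3/R\to0$, we have $||k_\xi|-R|\lesssim1/K$, and the polar angle $\vartheta_\xi$ of $k_\xi$ is within $o(K^{-2})$ of that of $\xi$. The terms of
\[
h_j(\vartheta)=\sum_\xi\big(|k_\xi|/R-1\big)\,\zeta\big(20K^2|\vartheta-\vartheta_\xi|\big)
\]
thus have disjoint supports in $I_j$, and $\|h_j\|_{C^2}\lesssim K^3/R$. Take $R=R_j\ge j$ so large that $\|h_j\|_{C^2}\le c\,2^{-j}$, with $c$ a small absolute constant. The domain given in polar coordinates by $\rho<1+\sum h_j(\vartheta)$ has the required properties.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
Let $D$ be as in Lemma \ref{lem-Jarnik}. Let $g\in C^\infty(\T^2)$ satisfy $0\le g\le1$, with $g=0$ within distance $1/3$ of $\Z^2$ and $g=1$ at distance at least $2/5$. Put $\alpha=\min\{\eta,1\}/8$. In polar coordinates $(\rho,\vartheta)$ centred at each $k\in\Z^2$, let
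\[
A=\alpha^{-1}e_\rho\otimes e_\rho+\alpha\,e_\vartheta\otimes e_\vartheta\qquad\text{for }\rho<1/4,
\]
and let $A=I$ outside these discs. Let $\Phi$ be the map $(\rho,\vartheta)\mapsto(\frac14(4\rho)^\alpha,\vartheta)$ in the discs and the identity elsewhere. If $\nabla\cdot A\nabla U=0$, then $U\circ\Phi^{-1}$ is harmonic. Constants may now depend on $\alpha$. We use the maximum principle, Harnack's inequality and the boundary H\"older estimate for measurable coefficients \cite[Chapter 8]{GT}.

\step{Step 1. Positive solutions.} Let $R=R_j$ be large, $k\in\Z^2\cap\partial D_R$ and $n=n(k)$. We claim that every solution $U\ge0$ in $D_R$, continuous up to the boundary, satisfies
\begin{gather}
\rho^{2\alpha}U(k+n/4)\lesssim U(k+\rho n)\lesssim\rho^{-2\alpha}U(k+n/4),\qquad0<\rho<1/16,\label{cone}\\
U\gtrsim R^{-1}U(k+n/4)\qquad\text{in }B(0,R/2).\label{Hopf}
\end{gather}
Measure $\vartheta$ from $n$. The sector $\{0<\rho<1,\ |\vartheta|<\pi/3\}$ lies in $D_R$, so the values of $U$ on each arc $\{\rho=\mathrm{const}\le1/4,\ |\vartheta|\le\pi/4\}$ are comparable. The functions
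\[
\rho^{2\alpha}\cos2\vartheta\qquad\text{and}\qquad(\rho^{-2\alpha}-4^{4\alpha}\rho^{2\alpha})\cos2\vartheta
\]
are positive solutions in $\{0<\rho<1/4,\ |\vartheta|<\pi/4\}$, and vanish on its straight sides. Comparison with the first gives the left inequality in \eqref{cone}. The second also vanishes for $\rho=1/4$. Comparing with it between the arcs of radii $\rho$ and $1/4$, and evaluating at $k+n/8$, gives the right inequality.

Since $|\Phi(y)-y|\le1/4$, the function $U\circ\Phi^{-1}$ is harmonic near a closed disc of radius $cR$ whose boundary contains $k+n$ and whose centre is at distance at least $cR$ from $\partial D_R$. On an arc of length $1/2$ around $k+n$ it is at least $cU(k+n/4)$. The mean value property and Harnack's inequality give \eqref{Hopf}.

\step{Step 2. Two nearby scales.} Put $\delta=1/R$ and $R'=R+2\delta$. Let $u$ and $u'$ be the solutions with boundary data $g$ in $D_R$ and $D_{R'}$. Both take values in $[0,1]$. By convexity $D_{R'}=D_R+2\delta D$, so every point of $\partial D_R$ is at distance between $\delta$ and $4\delta$ from $\partial D_{R'}$.

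Let $k$ be as in Step 1. A point of $\partial D_{R'}$ at distance $1/2$ from $k$ has $g=1$ in its $1/10$-neighbourhood. The boundary H\"older estimate and Harnack's inequality then give $u'(k+n/4)\gtrsim1$. By \eqref{cone} with $\rho=\delta/2$, and Harnack's inequality in $B(k,\delta)\subset D_{R'}$,
\begin{equation}\label{near}
u'\gtrsim\delta^{2\alpha}\qquad\text{in }B(k,\delta/2).
\end{equation}
Next, $u'-g\ge-C\delta$ on all of $\partial D_R$. This is clear where $g=0$. If $g(y)>0$, then $A=I$ in $B(y,1/12)$, and the claim follows from the boundary Lipschitz estimate for harmonic functions.

Let $U_k$ be the solution in $D_R$ with boundary data $\zeta(2|y-k|/\delta)$. The boundary H\"older estimate gives $U_k(k+c\delta n)\ge1/2$ for a small $c$. Hence $U_k\gtrsim\delta^{2\alpha}/R$ in $B(0,R/2)$, by \eqref{cone} and \eqref{Hopf}. Since $g=0$ near $k$, \eqref{near} and the maximum principle give
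\[
u'-u\ge c\,\delta^{2\alpha}\sum_{k\in\Z^2\cap\partial D_R}U_k-C\delta\qquad\text{in }D_R .
\]
For large $j$, Lemma \ref{lem-Jarnik} now yields
\begin{equation}\label{jump}
u'-u\ge cR^{2/3-1/j}R^{-1-4\alpha}-CR^{-1}\gtrsim R^{-1/3-4\alpha-1/j}\qquad\text{in }B(0,R/2).
\end{equation}

\step{Step 3. Conclusion.} With $\e=1/R$ and $\e'=1/R'$ we have $u(y)=u_\e(\e y)$ and $u'(y)=u_{\e'}(\e'y)$. As $u_0$ is smooth inside $D$, we have $|u_0(\e y)-u_0(\e'y)|\lesssim R^{-2}$ in $B(0,R/2)$. So \eqref{jump} implies
\[
\|u_\e-u_0\|_{L^2(D)}+\|u_{\e'}-u_0\|_{L^2(D)}\gtrsim R^{-1/3-4\alpha-1/j}.
\]
Since $4\alpha\le\eta/2$, for each large $j$ one of $\e,\e'$ can serve as $\e_j$.
\end{proof}

\subsection{Concluding comments}

Three questions are left open. First, we use the symmetry of $A$ in an essential way, starting with Lemmas \ref{lem-shift} and \ref{lem-bounded}, and we do not know the correct exponent for non-symmetric measurable coefficients. Second, we do not know whether the loss $\eta$ in Theorem \ref{thm-convex} can be removed for $d\ge3$. Third, in Theorem \ref{thm-sharp} the domain is of class $C^2$, and the ellipticity ratio grows as $\eta\to0$. The exponent $1/3$ is thus optimal over the whole class of Theorem \ref{thm-convex}, but a better one may hold for a fixed ellipticity ratio or for a smoother domain. The proof suggests that for a disc this is a problem on the distribution of lattice points near a circle.

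\appendix
\section{Two-scale estimates}

We record the standard estimates for the solutions of \eqref{dual} which were used above, cf. \cite[Chapter 3]{S}. Let $S$ be the convolution with a standard mollifier supported in $B(0,1)$. Bounding $Sh$ and $\nabla Sh$ on each unit cell, one finds for periodic $\psi\in L^2(\T^d)$ and any set $E$ that
\begin{equation}\label{smoothing}
\|\psi\,Sh\|_E+\|\psi\nabla Sh\|_E\lesssim\|\psi\|_{L^2(\T^d)}\|h\|_{E+B(0,1)}.
\end{equation}
Also $\|Sh-h\|\lesssim\|\nabla h\|$ in $\R^d$.

The periodic field $A(Q+\nabla\chi_Q)-A^0Q$ is divergence free with mean zero. So it equals $\nabla\cdot\sigma_Q$, where $\sigma_Q\in H^1(\T^d)$ is linear in $Q$ and skew-symmetric in its spatial indices. For a smooth matrix field $G$, define $\sigma[G]$ and $(\nabla\chi)[G]$ in the same way as $\chi[G]$. The product rule gives
\begin{equation}\label{identity}
A\nabla(v_0+\chi[G])-A^0\nabla v_0=(A-A^0)(\nabla v_0-G)+\nabla\cdot\sigma[G]+\mathsf B\nabla G,
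\end{equation}
where $\mathsf B\in L^2(\T^d)$ is a tensor built from $A\chi$ and $\sigma$. The field $\nabla\cdot\sigma[G]$ is divergence free.

\begin{lem}\label{lem-app}
Let $G=S\nabla v_0$. Let $G'$ be the product of $G$ and a smooth cut-off with bounded gradient, which equals $1$ at depth at least $11$ in $D_R$, and $0$ at depth at most $10$ and outside $D_R$. Then
\begin{itemize}
\item[(i)] $|a(v-v_0-\chi[G],w)|\lesssim\|\nabla w\|$ for all $w\in H^1_0(D_R)$;
\item[(ii)] $\|\nabla v-G'-(\nabla\chi)[G']\|_{D_R}\lesssim R^{1/2}$, and in particular $\|\nabla v\|_E\lesssim R^{1/2}$ for the set $E$ of points of depth less than $10$;
\item[(iii)] $|\int_{D_R}(A\nabla v-A^0\nabla v_0)\cdot\nabla w|\lesssim R^{1/2}\|\nabla w\|_{D_R}$ for all $w\in H^1(D_R)$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{H2} and the trace inequality, $\nabla v_0$ has $L^2$ norm $O(R^{1/2})$ in the $13$-neighbourhood of $\partial D_R$. With \eqref{smoothing} this gives
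\[
\|\nabla v_0-G\|+\|\psi\nabla G\|\lesssim1,\qquad\|\nabla v_0-G'\|_{D_R}+\|\psi\nabla G'\|\lesssim R^{1/2},
\]
where $\psi=|\chi|+|\mathsf B|$. For $w\in H^1_0(D_R)$ we have $a(v,w)=\int A^0\nabla v_0\cdot\nabla w$, so \eqref{identity} implies (i). The same argument with $G'$ and $w=v-v_0-\chi[G']\in H^1_0(D_R)$ gives $\|\nabla w\|\lesssim R^{1/2}$, and hence (ii). Finally, $\sigma[G']$ is skew-symmetric and compactly supported in $D_R$, so its divergence is orthogonal to all gradients. Now (iii) follows from the last estimate and \eqref{identity} for $G'$.
\end{proof}

\end{document}
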